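\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\bG}{\mathbf G}
\newcommand{\oW}{\overline W}
\newcommand{\tS}{\tilde S}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\title[A conjecture of Aschbacher and Guralnick]{Classes of maximal subgroups and a conjecture of Aschbacher and Guralnick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite group $G$, let $m(G)$ be the number of conjugacy classes of maximal subgroups and $k(G)$ the number of conjugacy classes of elements. Aschbacher and Guralnick conjectured that $m(G)<k(G)$. This was known for soluble groups and for large almost simple groups.

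We prove the conjecture for all finite groups, with at most finitely many exceptions. In fact $k(G)-m(G)$ tends to infinity with the order of an insoluble group $G$, even though $m(G)/k(G)$ can tend to $1$.

The main step is to show that, for all but finitely many pairs consisting of a finite group $H$ and a finite faithful irreducible $H$-module $V$,
$$|H^1(H,V)|\le k(V\rtimes H)-k(H).$$
\end{abstract}

\maketitle

\section{Introduction}

Given a finite group $G$, write $m(G)$ for the number of conjugacy classes of maximal subgroups of $G$, and $k(G)$ for the number of conjugacy classes of elements. Aschbacher and Guralnick \cite{AG} proposed the following, and proved it for soluble groups (see also \cite[Section 7]{FG} and \cite[Section 1]{GLT}).

\begin{conj}\label{conj}
Every finite group $G$ satisfies $m(G)<k(G)$.
\end{conj}

We establish the conjecture for every group of sufficiently large order.

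\begin{thm}\label{main}
There is an absolute constant $n_0$ such that $m(G)<k(G)$ for every finite group $G$ with $|G|>n_0$.
\end{thm}

In particular, $m(G)\le k(G)+c$ for all finite groups $G$, where $c$ is an absolute constant. Theorem~\ref{main} falls short of Conjecture~\ref{conj} by a finite set of groups. We know of no exception, but we give no value for $n_0$: the constants in the results that we quote, and in our own estimates, are not explicit. The proof depends on the classification of finite simple groups.

Earlier progress on the insoluble case concerns almost simple groups. Liebeck, Martin and Shalev \cite{LMS} bounded $m(G)$ for alternating and symmetric groups and for groups of Lie type of bounded rank, and Fulman and Guralnick \cite{FG} considered unbounded rank. Guralnick, Larsen and Tiep \cite{GLT} then proved that $m(G)=O((\log|G|)^3)$ for almost simple $G$, which gives the conjecture for all large almost simple groups. For arbitrary finite groups we are not aware of any earlier bound of the form $m(G)=O(k(G))$. The difficulty in leaving the almost simple case is real: Wall's related conjecture, that $G$ has fewer than $|G|$ maximal subgroups, fails for some affine groups because first cohomology groups can be large (see \cite{Lu2}).

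Elementary abelian $2$-groups satisfy $m(G)=k(G)-1$, so the inequality in Theorem~\ref{main} is best possible. For insoluble groups more is true.

\begin{thm}\label{insoluble}
For each integer $D$, only finitely many insoluble finite groups $G$ satisfy $k(G)-m(G)\le D$.
\end{thm}

The difference cannot be replaced by the ratio, since there are perfect groups for which $m(G)/k(G)$ is arbitrarily close to $1$ (see Proposition~\ref{example}).

Both theorems come from a comparison between faithful primitive actions and faithful irreducible representations. Let $m^*(G)$ be the number of conjugacy classes of core-free maximal subgroups of $G$, and let $k^*(G)$ be the number of faithful irreducible complex characters.

\begin{thm}\label{primitive}
All but finitely many finite groups $G$ satisfy $m^*(G)\le k^*(G)$.
\end{thm}

For affine groups this is a statement about cohomology, in which equality holds infinitely often.

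\begin{thm}\label{H1}
For all but finitely many pairs $(H,V)$, where $H$ is a finite group and $V$ is a finite faithful irreducible $H$-module,
$$|H^1(H,V)|\le k(V\rtimes H)-k(H).$$
\end{thm}

Our method has parallels with the work of Detomi, Lucchini and Roney-Dougal \cite{DLR} on coprime invariable generation. They reduce their problem to crown-based powers of a primitive monolithic group with socle $A$. When $A$ is abelian, they conjugate the generators of order coprime to $|A|$ into one complement, so that everything is decided by the generator that remains, and then ask when $A^t$ is a cyclic module. When $A=S^n$ is non-abelian, they weigh numbers of conjugacy classes of $S$ against $|\Out S|$. We apply a similar conjugation to whole subgroups of coprime order, and so bound cohomology. We use cyclic modules to produce characters of crown-based powers, which compensate for any exceptions to Theorem~\ref{primitive} among the quotients of $G$. A similar class count deals with non-abelian socles.

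Most of the work lies in the following result on simple groups.

\begin{thm}\label{simple}
Let $S$ be a sufficiently large non-abelian finite simple group, and let $W$ be an irreducible $\F_pS$-module with $H^1(S,W)\ne0$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $\displaystyle |H^1(S,W)|\le \frac{k(W\rtimes S)-k(S)}{|\Out S|}$.
\item[(ii)] $|H^1(S,W)|=|\End_S(W)|=q$, and $(S,|W|)$ is $(\SL_2(q),q^2)$ with $q$ even, or $(\PSL_2(q),q^4)$, or $(\Sz(q),q^4)$.
\end{enumerate}
\end{thm}

Section~\ref{sec:background} collects the tools that we need, and Section~\ref{sec:ex} describes the extremal examples. Assuming Theorem~\ref{simple}, we prove Theorem~\ref{H1} in Section~\ref{sec:H1} and Theorem~\ref{primitive} in Section~\ref{sec:primitive}, and we deduce Theorems~\ref{main} and \ref{insoluble} in Section~\ref{sec:main}. Theorem~\ref{simple} is proved in Section~\ref{sec:simple}.

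\section{Background material}\label{sec:background}

Sorting maximal subgroups by their cores and characters by their kernels gives the elementary identity
\begin{equation}\label{sum}
k(G)-m(G)=\sum_{N\trianglelefteq G}\bigl(k^*(G/N)-m^*(G/N)\bigr).
\end{equation}

A group $P$ is \emph{primitive} if $m^*(P)>0$, and \emph{monolithic} if it has just one minimal normal subgroup. If $L$ is primitive and monolithic with socle $A$, its \emph{crown-based power} $L_t$ consists of the elements of $L^t$ whose coordinates are all congruent modulo $A$. By a theorem of Baer (see \cite[Chapter 1]{BE}), a primitive group $P$ is of one of three types:
\begin{enumerate}
\item[(I)] $P=V\rtimes H$, with $V$ a faithful irreducible $H$-module;
\item[(II)] $P$ is monolithic with non-abelian socle;
\item[(III)] $P$ has exactly two minimal normal subgroups; they are non-abelian and isomorphic, and every core-free maximal subgroup complements both.
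\end{enumerate}
Conversely, every group as in (I) or (II) is primitive and monolithic.

\begin{thm}[Gasch\"utz \cite{Ga}]\label{gaschutz}
A finite group $G$ has a faithful irreducible character if and only if the product of its abelian minimal normal subgroups is a cyclic $G$-module.
\end{thm}

For a finite irreducible $G$-module $A$, the module $A^t$ is generated by $(v_1,\dots,v_t)$ precisely when the $v_i$ are linearly independent over $\End_G(A)$ (compare \cite[Section 4]{DLR}). So $A^t$ is cyclic if and only if $t\le\dim_{\End_G(A)}A$.

For a finite $\F_pH$-module $V$ we write $V^*$ for the dual and $V^K$ for the fixed points of $K\le H$, and we set
$$\kappa(H,V)=k(V\rtimes H)-k(H).$$

\begin{lemma}\label{kappa}
We have $\kappa(H,V)=\sum_\varphi k(H_\varphi)$, where $\varphi$ runs over representatives of the $H$-orbits on $V^*\setminus\{0\}$. Equivalently, $\kappa(H,V)$ is the number of $H$-orbits on pairs $(\varphi,x)$ with $0\neq\varphi\in V^*$ and $x\in H_\varphi$. In particular,
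$$\kappa(H,V)\ge\frac{|V|-1}{|H|}\qquad\text{and}\qquad
\kappa(H,V)\ge\sum_x\bigl(|(V^*)^{C_H(x)}|-1\bigr),$$
where $x$ runs over representatives of the classes of $H$. If $V$ is faithful and irreducible, then $k^*(V\rtimes H)=\kappa(H,V)$ and $m^*(V\rtimes H)=|H^1(H,V)|$.
\end{lemma}

\begin{proof}
Each linear character of $V$ extends to its inertia group in $V\rtimes H$, so the formula follows from Clifford theory. For fixed $x$, the pairs $(\varphi,x)$ with $\varphi$ fixed by $C_H(x)$ lie in distinct orbits, which gives the second inequality. If $V$ is faithful and irreducible then it is the only minimal normal subgroup of $V\rtimes H$, and the core-free maximal subgroups are its complements.
\end{proof}

The next lemma expresses, in terms of cocycles, the fact that a subgroup of coprime order can be conjugated into a given complement. Its use in cohomology goes back at least to \cite{AlG}. Our cocycles satisfy $\delta(xy)=\delta(x)+x\delta(y)$.

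\begin{lemma}\label{coprime}
Let $V$ be a $G$-module in characteristic $p$, and let $K$ be a $p'$-subgroup of $G$. Every class in $H^1(G,V)$ contains a cocycle $\delta$ that vanishes on $K$. For such a $\delta$, if $g\in G$ normalises a subgroup $K_0$ of $K$, then $\delta(g)\in V^{K_0}$.
\end{lemma}

\begin{proof}
The first claim holds because $H^1(K,V)=0$. If $x\in K_0$, then $x\delta(g)=\delta(xg)=\delta(g\cdot g^{-1}xg)=\delta(g)$.
\end{proof}

We shall use two consequences of the classification.

\begin{thm}[\cite{GH}]\label{half}
If $V$ is a faithful irreducible $\F_pH$-module, then $|H^1(H,V)|\le|V|^{1/2}$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{GLT}}]\label{GLT}
If $X$ is almost simple, then $m(X)=O((\log|X|)^3)$.
\end{thm}

For a non-abelian simple group $S$, let $c(S)$ be the number of orbits of $\Aut S$ on $\Irr(S)$. By Brauer's permutation lemma this is the number of orbits on conjugacy classes, so $c(S)\ge4$ by Burnside's $p^aq^b$ theorem. It is well known that $|\Out S|=O(\log|S|)$. Moreover $k(\Alt(n))$ is at least half the number of partitions of $n$, and $k(S)\ge q^r/(r+1)$ if $S$ is of Lie type, with rank $r$ and parameter $q$ as in Section~\ref{sec:simple} (see \cite{FG}). Since $c(S)\ge k(S)/|\Out S|$, it follows that
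\begin{equation}\label{growth}
c(S)/(\log|S|)^3\to\infty\quad\text{as }|S|\to\infty.
\end{equation}

\section{Examples}\label{sec:ex}

The following groups show that Theorems~\ref{primitive} and \ref{H1} are sharp, and that Conjecture~\ref{conj} is asymptotically sharp even for perfect groups. For $q=4$, the group $G$ is the one shown in \cite[Section 3]{DLR} to be extremal for coprime invariable generation.

\begin{prop}\label{example}
Let $q\ge4$ be a power of $2$, let $S=\SL_2(q)$ with natural module $V$, let $L=V\rtimes S$, and let $G$ be the crown-based power $L_2$. Then $m^*(L)=k^*(L)=q$, and
$$m(G)=q^2+q+m(S),\qquad k(G)=q^2+3q.$$
\end{prop}

\begin{proof}
We have $|H^1(S,V)|=q$ (see \cite{CPS}). The group $S$ is transitive on $V^*\setminus\{0\}$, with abelian stabilisers of order $q$. So the first claim follows from Lemma~\ref{kappa}.

The normal subgroups of $G=V^2\rtimes S$ are $1$, $V^2$, $G$, and $q+1$ minimal normal subgroups with quotient $L$. As $G$ is not primitive, $m(G)=m(S)+(q+1)q$. The faithful irreducible characters of $G$ are those lying over pairs of $\F_q$-independent elements of $V^*$, and these pairs form $q-1$ regular $S$-orbits. Since $k(S)=q+1$, we get $k(G)=(q+1)+(q+1)q+(q-1)$.
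\end{proof}

\section{Proof of Theorem \ref{H1}}\label{sec:H1}

The reduction of first cohomology to simple groups is standard (see \cite{AG}). We repeat it in order to keep track of $\kappa$.

\begin{lemma}\label{reduction}
Let $V$ be a faithful irreducible $\F_pH$-module with $H^1(H,V)\ne0$. Then $H$ is monolithic, with non-abelian socle $S^n$. Moreover, there is an almost simple group $X$ with socle $S$, and a faithful irreducible $\F_pX$-module $V_1$, such that
$$|V|=|V_1|^n,\qquad H^1(H,V)\cong H^1(X,V_1),\qquad \kappa(H,V)\ge\max\{n,\kappa(X,V_1)\}.$$
If $W$ is an irreducible $S$-submodule of $V_1$, then
$$|H^1(X,V_1)|\le|H^1(S,W)|,\qquad
\kappa(X,V_1)\ge\frac{\kappa(S,V_1)}{|X:S|}\ge\frac{\kappa(S,W)}{|\Out S|}.$$
\end{lemma}

\begin{proof}
We start with an observation. Let $U$ be an irreducible $\F_pY$-module, and suppose that $N_1,N_2\trianglelefteq Y$ centralise each other and both act non-trivially on $U$. Then $H^1(Y,U)=0$. Indeed, $U^{N_1}=0$, so $H^1(Y,U)\cong H^1(N_1,U)^Y$. As an $N_2$-module, $H^1(N_1,U)$ is a section of a direct power of $U$, so it has no trivial composition factor.

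It follows at once that $H$ has a unique minimal normal subgroup $N=S_1\times\dots\times S_n$, with each $S_i\cong S$ non-abelian. Also $H^1(N,V)\ne0$. Applying the observation to $N$, we see that just one $S_i$ acts non-trivially on some irreducible $N$-submodule of $V$. By Clifford's theorem the same holds for each of them. Hence $V=V_1\oplus\dots\oplus V_n$ with $V_i=[V,S_i]$, and $V$ is induced from the irreducible module $V_1$ for $H_1=N_H(S_1)$.

Shapiro's lemma gives $H^1(H,V)\cong H^1(H_1,V_1)$, so by the observation $C=C_H(S_1)$ acts trivially on $V_1$. Put $X=H_1/C$. Then $H^1(H_1,V_1)$ and $H^1(X,V_1)$ are both isomorphic to $H^1(S_1,V_1)^X$.

The number of non-zero coordinates of a vector of $V^*=\bigoplus V_i^*$ is $H$-invariant, so $\kappa(H,V)\ge n$. Non-zero vectors of $V_1^*$ are $H$-conjugate only if they are $X$-conjugate, and for such a vector $\varphi$ we have $X_\varphi=H_\varphi/C$. Hence $\kappa(H,V)\ge\kappa(X,V_1)$.

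Finally, $V_1$ embeds in the $X$-module induced from $W$, and the quotient has no trivial $S$-composition factor. So $H^1(X,V_1)$ embeds in $H^1(S,W)$, by Shapiro's lemma. As $W$ is a direct summand of the $S$-module $V_1$, the last inequalities follow by counting the pairs of Lemma~\ref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{H1}]
Since $\kappa(H,V)\ge1$, we may assume that $H^1(H,V)\ne0$, and use the notation of Lemma~\ref{reduction}. For a given $S$ there are finitely many possibilities for $(X,V_1)$, because $p$ divides $|X|$. As $\kappa(H,V)\ge n$ and $H\le\mathrm{GL}(V)$, each of them gives only finitely many exceptions. So it suffices to show that
$$|H^1(X,V_1)|\le\kappa(X,V_1)$$
when $S$ is large. This is immediate in case (i) of Theorem~\ref{simple}. Assume that case (ii) holds, and write $q=p^f$ and $E=\End_S(W)$. Then $|H^1(X,V_1)|\le q$ and $|\Out S|\le 2f$.

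First note that $\kappa(S,W)\ge q$. For $(\PSL_2(q),q^4)$ this holds because $(q^4-1)/|S|>q$. In the other two cases $W\cong W^*$ is the natural module. A Sylow $2$-subgroup $U$ is then the stabiliser of a non-zero vector, and $k(U)\ge|U:U'|=q$.

Suppose that $V_1\ne W$. Then $\kappa(S,V_1)\ge q^2-1$. If $|W|=q^4$, this follows from the first inequality in Lemma~\ref{kappa}. If $|W|=q^2$, it follows from the second, since $U$ is the centraliser of an involution. Hence $\kappa(X,V_1)\ge(q^2-1)/2f\ge q$.

Now let $V_1=W$, so that $X$ acts $E$-semilinearly. If this action is not linear, then $X$ fixes at most $\sqrt q$ elements of the $1$-dimensional $E$-space $H^1(S,W)$. Thus $|H^1(X,W)|\le\sqrt q\le q/2f\le\kappa(X,W)$ for large $q$.

If the action is linear, then $X$ preserves the isomorphism type of the $ES$-module $W$. Diagonal automorphisms preserve this type, whereas the field automorphisms carry $W$ to its $f$ pairwise non-isomorphic Galois conjugates. So either $X=S$, and we are done, or $q$ is odd and $X=\mathrm{PGL}_2(q)$. In the latter case $\kappa(X,W)\ge(q^4-1)/(q^3-q)>q$.
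\end{proof}

\section{Proof of Theorem \ref{primitive}}\label{sec:primitive}

Let $P$ be primitive of type (II), with socle $A=S_1\times\dots\times S_n$ and $S_i\cong S$. Put
$$P_1=N_P(S_1),\qquad C=C_P(S_1),\qquad K=S_2\times\dots\times S_n,\qquad X=P_1/C,$$
and identify $S_1$ with the socle of $X$. Let $t$ be the number of normal subgroups $Z$ of $P_1$ such that $K\le Z\le C$ and $C/Z\cong S$. The division into cases in the next proof is that of Aschbacher and Scott \cite{AS} and Kov\'acs \cite{Ko}.

\begin{lemma}\label{upper}
$m^*(P)\le m(X)+(n-1+t)|\Out S|$.
\end{lemma}

\begin{proof}
Let $M$ be a core-free maximal subgroup, so that $MA=P$. Put $M_1=M\cap P_1$ and $D=M\cap A$, and let $R$ be the projection of $D$ to $S_1$. By maximality, no $M$-invariant subgroup lies strictly between $D$ and $A$, and if $D\ne1$ then $M=N_P(D)$.

Suppose first that $M_1C\ne P_1$. Then the image of $M_1$ in $X$ lies in a maximal subgroup $Y$, and $YS_1=X$. The subgroup $Y\cap S_1$ is proper in $S_1$, contains $R$ and is normalised by $M_1$. It is non-trivial, because the socle of an almost simple primitive permutation group is never regular \cite{LPS}. Its $M$-conjugates, one in each $S_i$, generate a proper subgroup of $A$ containing $D$, so they generate $D$. Since $YS_1=X$, the $P$-conjugates of $Y\cap S_1$ lying in $S_i$ form a single $S_i$-class. Thus the class of $Y$ determines the class of $D$, and hence that of $M$. This case gives at most $m(X)$ classes.

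From now on $M_1C=P_1$, so that $R=S_1$ or $R=1$.

Let $R=S_1$. Then $D$ is a proper subdirect subgroup of $A$. So it is a direct product of full diagonal subgroups, indexed by the parts of an $M$-invariant partition of $\{1,\dots,n\}$ into sets of size at least $2$. By a \emph{link} we mean an isomorphism between two different simple factors of the socle, taken modulo inner automorphisms. If $i\neq j$ lie in the same part, then $D$ satisfies an equation $x_j=\phi_{ij}(x_i)$, which defines a link. These links determine $D$ up to $A$-conjugacy. They form a $P$-invariant set, because $A$ acts trivially on links.

Choose one of them, from $S_1$ to $S_j$ say. The equations of $D$ belonging to its $P$-orbit define an $M$-invariant proper subgroup of $A$ containing $D$, so they define $D$. Hence every link of $D$ is obtained from this orbit by composition and inversion, and the chosen link determines the class of $M$. This gives at most $(n-1)|\Out S|$ classes.

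Finally let $R=1$, so that $M$ complements $A$, and use bars for images in $P_1/K$. By \cite[Theorem 2]{AS}, the map $M\mapsto\overline{M_1}$ induces a bijection between the classes of complements to $A$ in $P$ and the classes of complements to $S_1$ in $\overline{P_1}$. The group $\Gamma=\overline{M_1}\cap(S_1\times\overline C)$ is the graph of a homomorphism $\theta:\overline C\to S_1$, which is onto because $M_1C=P_1$. So no non-trivial element of $S_1$ normalises $\Gamma$, and $\overline{M_1}$ is the normaliser of $\Gamma$. The kernel $\overline{M_1}\cap\overline C$ of $\theta$ is normalised by $\overline{M_1}$ and centralised by $S_1$, so it is normal in $\overline{P_1}$. There are at most $t$ choices for this kernel, and then at most $|\Out S|$ choices for $\theta$ up to $S_1$-conjugacy.
\end{proof}

\begin{lemma}\label{lower}
$k^*(P)\ge(c(S)-1)(n+t)^2/3$.
\end{lemma}

\begin{proof}
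Write $c=c(S)$. An irreducible character of $P$ is faithful if it lies over a non-trivial $\chi_1\times\dots\times\chi_n\in\Irr(A)$. The number $j$ of non-trivial $\chi_i$ is constant on each $P$-orbit, and so is the multiset of their $\Aut S$-orbits. For $2\le j\le n$, the multisets with at most two distinct members already give
$$(c-1)+\binom{c-1}2(j-1)\ge(c-1)j$$
orbits, since $c\ge4$.

Now consider $j=1$. Let $Z_0$ be the intersection of $C$ and the $t$ subgroups $Z$. Then $S_1C/Z_0\cong S^{t+1}$, and each of its simple factors is normal in $P_1/Z_0$. Its irreducible characters that are non-trivial on $S_1$ therefore form at least $(c-1)c^t$ orbits under $P_1$. So at least this many irreducible characters of $P_1$ lie over non-trivial characters $\chi\times1\times\dots\times1$ of $A$. An element of $P$ taking one character of this form to another lies in $P_1$. By the Clifford correspondence, our characters of $P_1$ induce to distinct irreducible characters of $P$. Altogether
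$$\frac{k^*(P)}{c-1}\ge c^t+\sum_{j=2}^nj\ge t^2+\frac{n^2}2\ge\frac{(n+t)^2}3.\qedhere$$
\end{proof}

\begin{prop}\label{nonabelian}
As $|P|\to\infty$ through primitive groups with non-abelian socle, $k^*(P)/m^*(P)\to\infty$.
\end{prop}

\begin{proof}
Let $S^n$ be a minimal normal subgroup of $P$. We claim that
\begin{equation}\label{ratio}
\frac{m^*(P)}{k^*(P)}=O\left(\frac{(\log|S|)^3}{n\,c(S)}\right).
\end{equation}
For type (II), this follows from the last two lemmas and Theorem~\ref{GLT}.

Let $P$ have type (III), with minimal normal subgroups $A$ and $A'$. A core-free maximal subgroup $M$ is the normaliser of $M\cap AA'$, which is the graph of an isomorphism $A\to A'$. This isomorphism defines $n$ links, which form a single $P$-orbit and determine the class of $M$. Hence $m^*(P)\le n|\Out S|$. The irreducible characters of $A\times A'$ that are non-trivial on both factors form at least $n^2(c(S)-1)^2$ orbits under $P$, and every irreducible character of $P$ over them is faithful. So \eqref{ratio} holds again.

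Since $|P|$ is bounded in terms of $|S|$ and $n$, the result follows from \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primitive}]
If $G$ is not primitive then $m^*(G)=0$. For type (I), apply Theorem~\ref{H1} and Lemma~\ref{kappa}. For types (II) and (III), apply Proposition~\ref{nonabelian}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{insoluble}}\label{sec:main}

An exception to Theorem~\ref{primitive} could occur arbitrarily often in the sum \eqref{sum}. We show that the other terms then outweigh it.

Call a group $P$ \emph{ample} if $k^*(P)\ge2m^*(P)$. Groups that are not primitive are ample. A soluble primitive group satisfies $m^*(P)=1\le k^*(P)$, by Lemmas~\ref{kappa} and \ref{reduction}. By Theorem~\ref{primitive} and Proposition~\ref{nonabelian}, we may fix $b_0$ such that every primitive group $P$ with $|P|>b_0$ satisfies $m^*(P)\le k^*(P)$, and is ample if its socle is non-abelian.

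Let $k_a(G)$ be the number of $\chi\in\Irr(G)$ for which $G/\ker\chi$ is ample. Let $e_b(G)$ be the number of $N\trianglelefteq G$ for which $G/N$ is primitive, insoluble and of order at most $b$. By \eqref{sum}, there is an absolute constant $C_0$ such that
\begin{equation}\label{defect}
k(G)-m(G)\ge\tfrac12k_a(G)-C_0\,e_{b_0}(G).
\end{equation}

\begin{lemma}\label{pairs}
For each $b\ge b_0$ there is a constant $C_b$ such that every finite group $G$ satisfies
$$k_a(G)\ge\frac1{C_b}\binom{e_b(G)}2-e_b(G).$$
\end{lemma}

\begin{proof}
Let $N_1\ne N_2$ be counted by $e_b(G)$, and put $P=G/(N_1\cap N_2)$. As $|P|\le b^2$, the number of pairs with the same intersection is at most some constant $C_b$.

Let $A$ be the product of the abelian minimal normal subgroups of $P$. It embeds in $A_1\times A_2$, where $A_i$ is its image in $G/N_i$. If $A_i\ne1$, then $A_i$ is the socle of $G/N_i$, and it has dimension at least $2$ over $\End_G(A_i)$ because $G/N_i$ is insoluble. Hence the semisimple module $A_1\times A_2$ is cyclic, whether or not $A_1\cong A_2$, and so is $A$. By Theorem~\ref{gaschutz}, $N_1\cap N_2$ is the kernel of an irreducible character of $G$.

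This character is counted by $k_a(G)$ if $P$ is ample. Otherwise $P$ is primitive. Then either $P$ is monolithic, so that $N_1\cap N_2\in\{N_1,N_2\}$, or $P$ has type (III) and order at most $b_0$. In both cases $N_1\cap N_2$ is one of the subgroups counted by $e_b(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{insoluble}]
Let $G$ be insoluble, with $k(G)-m(G)\le D$. In this proof ``bounded'' means bounded in terms of $D$. By \eqref{defect} and Lemma~\ref{pairs}, $e_{b_0}(G)$ is bounded, and hence so is $k_a(G)$. Every ample quotient $P$ of $G$ has $k^*(P)\le k_a(G)$. By Proposition~\ref{nonabelian}, the primitive quotients of $G$ with non-abelian socle therefore have bounded order.

Now let $V\rtimes H$ be an insoluble quotient of type (I) that is not ample. If $H^1(H,V)\ne0$, then $H$ is primitive with non-abelian socle by Lemma~\ref{reduction}, so $|H|$ is bounded. As $V$ is irreducible, in characteristic dividing $|H|$, its order is bounded too. If $H^1(H,V)=0$, then $\kappa(H,V)=1$, so $H$ is regular on $V^*\setminus\{0\}$. Since $H$ is insoluble, Zassenhaus's classification of the finite sharply $2$-transitive groups gives $|V|\in\{11^2,29^2,59^2\}$ (see \cite[Section 7.6]{DM}).

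Thus there is a bounded $b\ge b_0$ such that every insoluble quotient of $G$ is either ample, or primitive of order at most $b$. By Lemma~\ref{pairs}, $e_b(G)$ is bounded. Let $R$ be the last term of the derived series of $G$. The number $D_1$ of irreducible characters of $G$ that are non-trivial on $R$ is at most $k_a(G)+b\,e_b(G)$, so it is bounded.

As $G$ has a non-abelian chief factor, it has a quotient of type (II). Let $\psi$ be a faithful irreducible character of this quotient. Then $\psi(1)$ is bounded, and $\psi$ is non-trivial on $R$. For each $\chi\in\Irr(G/R)$, choose an irreducible constituent $\theta$ of $\chi\psi$ that is non-trivial on $R$. Then $\chi$ is a constituent of $\theta\overline\psi$ of degree at least $\theta(1)/\psi(1)$, so each $\theta$ is chosen at most $\psi(1)^2$ times. Hence $k(G)\le D_1(1+\psi(1)^2)$ is bounded. By Landau's theorem \cite{La}, only finitely many groups have a given number of conjugacy classes.
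\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The soluble case is the theorem of \cite{AG}: every term of \eqref{sum} is then non-negative, and the term for $N=G$ equals $1$. For insoluble groups, take $D=0$ in Theorem~\ref{insoluble}.
\end{proof}

\section{Proof of Theorem \ref{simple}}\label{sec:simple}

Call a pair $(S,W)$ \emph{bad} if $H^1(S,W)\ne0$ and neither (i) nor (ii) of Theorem~\ref{simple} holds. Each $S$ lies in only finitely many bad pairs, and we must show that there are finitely many in all.

Let $\K$ be an algebraic closure of $\F_p$. Embed the field $E=\End_S(W)$ in $\K$, and put
$$Q=|E|,\qquad \oW=W\otimes_E\K,\qquad h=\dim H^1(S,\oW).$$
Then $\oW$ is irreducible, $|W|=Q^{\dim\oW}$ and $|H^1(S,W)|=Q^h$. Changing the embedding replaces $\oW$ by a Frobenius twist $\oW^{(i)}$.

\begin{lemma}\label{first}
If $(S,W)$ is bad and $S$ is sufficiently large, then $|W|<|S|^3$ and $S$ is of Lie type in characteristic $p$.
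\end{lemma}

\begin{proof}
If $|W|\ge|S|^3$, then Lemma~\ref{kappa} and Theorem~\ref{half} give
$$\kappa(S,W)\ge\frac{|W|}{2|S|}\ge\tfrac12|S|^{1/2}|H^1(S,W)|,$$
and (i) holds. So $|W|<|S|^3$, and $\dim\oW<3\log_2|S|$. For groups of Lie type in characteristic other than $p$, the lower bounds of \cite{LS} for $\dim\oW$ grow faster than any power of $\log|S|$, so these groups are excluded.

Let $S=\Alt(n)$. By \cite{Ja}, for large $n$ an irreducible $\K\Sym(n)$-module of dimension less than $n(n-5)/2$ is, up to a sign twist, trivial or the fully deleted permutation module. So $W$ is the fully deleted permutation module, and $Q=p\le n$. We have $H^1(S,\F_p^n)=\Hom(\Alt(n-1),\F_p)=0$ and $\dim H^2(S,\F_p)\le1$, so the long exact sequences give $h\le2$. Some vector of $W^*\cong W$ has stabiliser isomorphic to $\Alt(n-2)$ or $\Sym(n-2)$. Hence $\kappa(S,W)>2n^2$ for large $n$, and (i) holds.
\end{proof}

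From now on $|W|<|S|^3$ and $S=\tS/Z(\tS)$, where $\tS=\bG^F$ for a simply connected simple algebraic group $\bG$ of rank $r$ over $\K$ and a Steinberg endomorphism $F$. When $p=2$ we regard type $B_r$ as $C_r$. Let $q$ be the absolute value of the eigenvalues of $F$ on the weight lattice, so that in this section the Suzuki and Ree groups are ${}^2B_2(q^2)$, ${}^2G_2(q^2)$ and ${}^2F_4(q^2)$. Then $|\tS|<q^{\dim\bG}$. The centre of $\tS$ is a $p'$-group of order at most $r+1$, so $h=\dim H^1(\tS,\oW)$ and $\kappa(\tS,W)\le(r+1)\kappa(S,W)$. Standard facts about these groups and their modules can be found in \cite{GLS,Hu}.

Suppose that $S$ is not a Suzuki or Ree group, and let $q=p^f$. By Steinberg's theorems,
$$\oW\cong L(\lambda_0)\otimes L(\lambda_1)^{(1)}\otimes\dots\otimes L(\lambda_{f-1})^{(f-1)}$$
for unique restricted weights $\lambda_i$. Let $s$ be the number of non-zero $\lambda_i$. A Frobenius twist shifts the sequence $(\lambda_i)$ cyclically, and applies the diagram automorphism associated with $F$ to the term that wraps round. We have $Q=p^g$, where $g$ is the least positive integer with $\oW^{(g)}\cong\oW$. Put $f_0=\gcd(f,g)$ and $u=f/f_0$. Then the sequence consists of $u$ blocks of length $f_0$, each of which is the image of the first under a diagram automorphism. Therefore
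\begin{equation}\label{size}
u\mid s,\qquad Q\ge q^{1/u},\qquad \dim\oW<3s\dim\bG.
\end{equation}

\begin{lemma}\label{rank}
The rank $r$ is bounded for bad pairs.
\end{lemma}

\begin{proof}
Let $r$ be large. Then $S=\Omega/Z(\Omega)$, where $\Omega$ is a quasisimple classical group with natural module $N$ of dimension $n$. By \cite[Theorem 5.1]{Lu}, a non-trivial restricted irreducible module of dimension at most $r^3/8$ has highest weight $\omega_1$, $\omega_2$ or $2\omega_1$ up to duality, or $\omega_1+\omega_r$ in type $A_r$. Here $L(\omega_1)$ is the natural module, and the others have dimension of order $n^2$. By \eqref{size}, $n^s\le\dim\oW<3sn^2$. So $s\le2$, every non-zero $\lambda_i$ is on this list, and if $s=2$ then both factors are twists of the natural module or its dual. In all cases $\oW$ is a composition factor of $N_1$ or $N_1\otimes N_2$, where each $N_i$ is a Frobenius twist of $N\otimes\K$ or its dual.

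Take a standard basis of $N$. It consists of $e_1,\dots,e_l$ in the linear case, and otherwise of hyperbolic pairs $e_1,e_1',\dots,e_l,e_l'$ and at most two further vectors. Permuting the indices embeds $\Alt(l)$ in $\Omega$. For $1\le i<l$, let $J_i$ be the copy of $\SL_2(q)$, or $\SL_2(q^2)$ in the unitary case, that acts naturally on $\langle e_i,e_{i+1}\rangle$, preserves $\langle e_i',e_{i+1}'\rangle$ and fixes the other basis vectors. Outside the linear case, let $J_l$ be the quasisimple classical group on the orthogonal complement of the first $l-3$ hyperbolic pairs. The $J_i$ generate $\Omega$. Each is $2$-generated, and is centralised by the pointwise stabiliser of three indices.

Choose $\ell\in\{3,5\}$ with $\ell\ne p$, and let $K$ be a Sylow $\ell$-subgroup of $\Alt(l)$. Then $K$ is a direct product of $O(\log l)$ iterated wreath products of cyclic groups of order $\ell$, one for each orbit. A point stabiliser in one of these factors is again such a product. So the pointwise stabiliser in $K$ of at most four indices has $O(\log l)$ orbits, and that of at most three indices has $O(\log^2l)$ orbits on ordered pairs.

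In particular, the $J_i$ fall into $O(\log^2l)$ classes under $K$. Hence $\Omega$ is generated by $K$ and $O(\log^2l)$ elements $g_j$, each centralising the stabiliser $K_j$ in $K$ of three indices. Now $N_1$ and $N_1\otimes N_2$ are permutation modules for the $p'$-group $K_j$, so $\dim\oW^{K_j}=O(\log^2l)$. Lemma~\ref{coprime} gives $h=O(\log^4l)$.

On the other hand, our list of weights shows that $\langle J_3,\dots,J_{l-3}\rangle$ fixes a highest weight vector of $\oW^*$, and hence a non-zero vector of $W^*$. This subgroup contains $\SL_{l-4}(q)$, and so $\mathrm{GL}_{l-5}(q)$. There are at least $q^{l-5}/2l$ monic irreducible polynomials of degree $l-5$ over $\F_q$. Each divides the characteristic polynomial on $N$ of some element of this subgroup, and at most two can divide the same one, as $n\le2l+2$. Thus at least $q^{l-5}/4l$ classes of $\Omega$ have non-zero fixed points on $W^*$, and
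$$\kappa(S,W)\ge\frac{q^{l-5}}{4ln}.$$
Since $Q\le q^2$ and $|\Out S|\le8nq$, conclusion (i) holds once $l$ is large, for all $q$.
\end{proof}

Assume now, for a contradiction, that there are infinitely many bad pairs. By Lemmas~\ref{first} and \ref{rank}, there is a sequence of them of one Lie type with $q\to\infty$. All asymptotic notation refers to this sequence, and we pass to subsequences freely. We write $x\gg y$ for $y=O(x)$.

Let $\mathbf T$ be an $F$-stable maximal torus in an $F$-stable Borel subgroup of $\bG$. Put $T=\mathbf T^F$, and let $B=UT$ be the corresponding Borel subgroup of $\tS$. Let $\Lambda$ be the weight lattice, $\Phi$ the root system and $\Delta$ the set of simple roots. Scale the Euclidean norm so that non-zero elements of $\Lambda$ have norm at least $1$. Two weights agree on $T$ if and only if their difference lies in $(F-1)\Lambda$. As $F$ acts as $q$ times an isometry,
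\begin{equation}\label{separate}
\text{a weight of norm less than $q-1$ that is trivial on $T$ is zero.}
\end{equation}
The shift in the next proof is familiar from the theory of generic cohomology (see \cite{PSS}).

\begin{lemma}\label{shift}
We may assume that $\oW$ is the restriction of an irreducible $\bG$-module of bounded dimension, whose weights have norm $o(q)$. For types ${}^2B_2$, ${}^2G_2$ and ${}^2F_4$ it has dimension $4$, $7$ and $26$ respectively, and $Q=q^2$.
\end{lemma}

\begin{proof}
First exclude these three types. Since $\dim\oW\ge2^s$, \eqref{size} bounds $s$ and $\dim\oW$. The $\lambda_i$ are bounded too, because $\dim L(\lambda_i)>\langle\lambda_i,\alpha^\vee\rangle$ for $\alpha\in\Delta$. Some gap between cyclically consecutive non-zero $\lambda_i$ has length at least $f/s$. So after a twist we may assume that
\begin{equation}\label{gap}
\lambda_i=0\quad\text{for }i>f-f/s.
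\end{equation}
All weights then have norm $O(q^{1-1/s})$.

For the three remaining types, $q^2=p^f$ with $f$ odd. The module $\oW$ is a tensor product of twists, by $s$ different powers of the Frobenius map, of modules of dimension $4$; or $7$ or $27$; or $26$, $246$ or $4096$, respectively. As before $Q\ge q^{2/u}$, where $u$ divides both $s$ and $f$. The condition $|W|<|S|^3$ says that $(\dim\oW)/u$ is less than $15$, $21$ or $78$, respectively. This forces $s=u=1$, with the factor of smallest dimension. After a twist its weights are bounded.
\end{proof}

Let $\Sigma=\{p^j\alpha: j\in\mathbb Z,\ \alpha\in\Phi\}$. For $\alpha\in\Phi$, let $a_\alpha$ be the sum over $j\in\mathbb Z$ of the multiplicities of $p^j\alpha$ in $\oW$, and put $a=\sum_{\alpha\in\Delta}a_\alpha$. Let $z$ be the multiplicity of the zero weight, and let $w$ be the total multiplicity of the weights outside $\Sigma\cup\{0\}$.

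Let $\gamma$ be the Coxeter number, so that $\gamma\ge r+1$ and $\dim\bG=r(\gamma+1)$. The number $a_\alpha$ depends only on the length of $\alpha$, and for each length there are $\gamma$ times as many roots as simple roots. Hence
\begin{equation}\label{dim}
\dim\oW=\gamma a+z+w.
\end{equation}
The next estimate follows the method of Cline, Parshall and Scott \cite{CPS}.

\begin{lemma}\label{borel}
For large $q$ we have $h\le a-z$. If $\tS=\SL_{r+1}(q)$ and $z=0$, then $h\le a_\alpha$ for each root $\alpha$.
\end{lemma}

\begin{proof}
As $|\tS:B|$ is coprime to $p$, we have $h\le\dim H^1(B,\oW)$. For a $\K B$-module $Y$, let $\mathcal Z(Y)$ be the space of cocycles $B\to Y$ that vanish on $T$. By Lemma~\ref{coprime}, $\mathcal Z(\oW)$ maps onto $H^1(B,\oW)$, with kernel isomorphic to $\oW^T/\oW^B$. By \eqref{separate}, $\oW^T$ is the zero weight space. Since $\oW^U$ is the highest weight space, $\oW^B=0$. So $h\le\dim\mathcal Z(\oW)-z$.

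The functor $\mathcal Z$ is left exact, and $\oW$ has a $B$-filtration whose factors are the lines $\K_\mu$ given by its weights. Also $\mathcal Z(\K_\mu)\cong\Hom_T(U,\K_\mu)$. Put $\Sigma_\Delta=\{p^j\alpha:j\in\mathbb Z,\ \alpha\in\Delta\}$. It now suffices to show that, for each weight $\mu$ of $\oW$, the space $\Hom_T(U,\K_\mu)$ has dimension at most $1$, and is zero unless $\mu\in\Sigma_\Delta$.

The set $\Sigma_\Delta$ is permuted by $F$, and its elements define characters of the $p'$-group $T$. For large $q$, the group $U/U'$ is a direct sum of additive groups of fields, one for each orbit of $F$ on the simple root subgroups of $\bG$ (see \cite{Ho} and \cite[Section 3.3]{GLS}). An orbit of length $e$ gives $\F_{q^e}$, on which $T$ acts through one of the corresponding simple roots. Taking the maps $x\mapsto x^{p^j}$ on these summands, we obtain a basis of $\Hom(U,\K)$ indexed by the $F$-orbits on $\Sigma_\Delta$. The basis element for the orbit of $\sigma$ is equivariant for the character $\sigma|_T$.

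Suppose that $\mu$ agrees on $T$ with $\sigma\in\Sigma_\Delta$. Choose $\sigma$ in its $F$-orbit so that $1/2<\|\sigma\|\le q/2$, and let $j\ge0$ be minimal with $p^j\sigma\in\Lambda$. If $j>0$, then $p^j\sigma$ is no longer than a root, so $p^j$ is bounded. In either case $\|p^j(\mu-\sigma)\|\le q/2+o(q)$, and \eqref{separate} gives $\mu=\sigma$. So $\mu\in\Sigma_\Delta$, and only the orbit of $\mu$ contributes. This proves the first claim.

Now let $\tS=\SL_{r+1}(q)$ and $z=0$. By Lemma~\ref{coprime}, a cocycle that vanishes on $T$ vanishes on all monomial matrices. Together with the root subgroup $U_\alpha$, these generate $\tS$. So the cocycle is determined by its restriction to $U_\alpha T$, and the same argument with $U_\alpha$ in place of $U$ gives $h\le a_\alpha$.
\end{proof}

For types ${}^2B_2$, ${}^2G_2$ and ${}^2F_4$, the modules of Lemma~\ref{shift} have $(a,z)=(1,0)$, $(1,1)$ and $(2,2)$. So either $h=0$, or $S$ is a Suzuki group and (ii) holds. These types are therefore excluded.

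Write $Q=q^\nu$. As $g$ divides $6f$ and $\nu\ge1/u$, there are finitely many possibilities for $\nu$. So we may assume that $\nu$, $s$, $u$, $h$, $z$, $w$ and the $a_\alpha$ are constant along our sequence. Since the pairs are bad, $\kappa(\tS,W)=O(q^{\nu h}\log q)$. Consequently
\begin{equation}\label{test}
\kappa(\tS,W)\gg q^x\quad\text{implies}\quad x\le\nu h.
\end{equation}
In particular, the first inequality of Lemma~\ref{kappa} gives
\begin{equation}\label{orbits}
\nu(\dim\oW-h)\le r(\gamma+1).
\end{equation}

\begin{lemma}\label{subfield}
If $u\ge2$, then $z>0$ and $w\ge(r+1)^u$.
\end{lemma}

\begin{proof}
Put $q_0=p^{f_0}$. Grouping the factors into blocks gives $\oW=\bigotimes_{j=0}^{u-1}W_j^{(jf_0)}$, where each $W_j$ is a twist of $W_0$ by a graph automorphism. By \eqref{gap}, the weights of $W_j$ have norm $O(q_0q^{-1/s})=o(q_0)$. The weights of $\oW$ are the sums $\mu=\sum_jq_0^j\mu_j$, with $\mu_j$ a weight of $W_j$.

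We claim that $\mu\notin\Sigma\cup\{0\}$ if at least two of the $\mu_j$ are non-zero. Let $i$ be minimal with $\mu_i\ne0$. Then $\mu/q_0^i$ is congruent to $\mu_i$ modulo $q_0\Lambda$, and has norm at least $q_0/2$. If it were equal to $p^b\alpha$ with $\alpha\in\Phi$, then $p^b\gg q_0$, and $\mu_i$ would be a non-zero element of $\min(p^b,q_0)\Lambda$. This contradicts $\|\mu_i\|=o(q_0)$.

Each $W_j$ has at least $r+1$ non-zero weights, so $w\ge(r+1)^u$. Since $a\ge h>0$, some weight lies in $\Sigma$. By the claim, some $W_j$ has the weight zero. Then they all do, and $z>0$.
\end{proof}

\begin{lemma}\label{zero}
We have $z=0$ and $u=1$.
\end{lemma}

\begin{proof}
Suppose that $z>0$. The elements of $T$ with centraliser $T$ meet $\gg q^r$ classes of $\tS$, and $T$ fixes $Q^z$ vectors of $W^*$. By Lemma~\ref{kappa} and \eqref{test}, $\nu h\ge r+\nu z$. So $\nu a\ge r+2\nu z$, by Lemma~\ref{borel}. Now \eqref{dim}, \eqref{orbits} and Lemma~\ref{borel} give
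$$r(\gamma+1)\ge\nu\bigl((\gamma-1)a+2z+w\bigr)\ge r(\gamma-1)+\nu(2\gamma z+w).$$
As $\nu\ge1/u$ and $\gamma\ge r+1$, we obtain $2(r+1)+w\le2ru$. This is false if $u=1$. If $u\ge2$, then $w\ge(r+1)^u>ru+r\binom u2$ and $2+\binom u2\ge u$, so it is false again. Hence $z=0$, and $u=1$ by Lemma~\ref{subfield}.
\end{proof}

It follows that $\nu$ is a positive integer, equal to $1$ if $\tS$ is untwisted. Since $h\le a\le(\dim\oW)/\gamma$, \eqref{orbits} yields
\begin{equation}\label{small}
\nu\dim\oW\le\frac{\gamma}{\gamma-1}\dim\bG.
\end{equation}

\begin{lemma}\label{one}
If $r\ge2$, then $\tS$ is untwisted and $\nu=h=1$.
\end{lemma}

\begin{proof}
Suppose first that $s=1$, so that $\oW$ is restricted. Call $p$ \emph{special} if $p=2$ and $\Phi$ has two root lengths, or if $p=3$ and $\Phi=G_2$. If $p$ is not special, then $\oW$ has the same set of weights as the corresponding Weyl module, by Premet's theorem \cite{Pr}. Moreover no root lies in $p\Lambda$, so the weights of $\oW$ in $\Sigma$ lie in the root lattice. As $a>0$, zero is then a weight, contrary to Lemma~\ref{zero}.

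So $p$ is special, and $\tS$ is untwisted. By \cite{Lu}, in special characteristic the restricted irreducible modules that satisfy \eqref{small} and have no zero weight are among the natural and spin modules for $C_r$ and the $6$-dimensional module for $G_2$, all with $p=2$. Each of these has $a\le1$, so $h=1$.

Now let $s\ge2$, and let $d$ be the least dimension of a non-trivial irreducible $\bG$-module. Outside type $A_r$ we have $\gamma\ge4$ and $d^2>\frac43\dim\bG$, contrary to \eqref{small}. In type $A_r$, \eqref{small} reads $\nu\dim\oW\le(r+1)(r+2)$. So $\nu=1$, and some $L(\lambda_i)$ is the natural module or its dual. But $\nu=1$ means that the diagram automorphism associated with $F$ fixes every $\lambda_i$. Hence $\tS=\SL_{r+1}(q)$, and $h\le a_\alpha$ by Lemma~\ref{borel}. Finally, \eqref{dim} and \eqref{orbits} give $(r^2+r-1)a_\alpha\le r^2+2r$, so $a_\alpha\le1$.
\end{proof}

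\begin{proof}[Proof of Theorem \ref{simple}]
It remains to derive a contradiction from our sequence of bad pairs.

Suppose that $r\ge2$, so that Lemma~\ref{one} applies. Choose a root $\alpha$ with $a_\alpha>0$, and let $T_\alpha$ be the kernel of $\alpha$ on $T$. This $p'$-group has non-zero fixed points on $\oW$, and so on $W^*$. It commutes with the $p$-group $U_\alpha$. Hence $T_\alpha\times U_\alpha$ fixes a non-zero $E$-subspace of $W^*$, which has at least $q$ elements.

We have $|T_\alpha|\ge(q-1)^{r-1}$, and all but $O(q^{r-2})$ elements $x\in T_\alpha$ satisfy $\beta(x)\ne1$ for every root $\beta\ne\pm\alpha$. As $\bG$ is simply connected, the centraliser in $\bG$ of such an $x$ is generated by $\mathbf T$ and the root subgroups for $\pm\alpha$. Fix $1\ne y\in U_\alpha$. Then $C_{\tS}(xy)=T_\alpha\times U_\alpha$. Conjugate elements of $\mathbf T$ are conjugate under the Weyl group, so the elements $xy$ meet $\gg q^{r-1}$ classes of $\tS$. By Lemma~\ref{kappa}, $\kappa(\tS,W)\gg q^r$. Now \eqref{test} gives $r\le\nu h=1$, which is absurd.

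So $r=1$, that is, $S=\PSL_2(q)$ and $Q=q$. By \eqref{dim}, \eqref{orbits} and Lemma~\ref{borel}, $2a+w\le3+h\le3+a$. Also $a\ge1$, and $w$ is even because the weights are symmetric about zero. If $w=2$, then $a=h=1$ and $|W|=q^4$. If $w=0$, then the highest weight lies in $\Sigma$. For odd $p$ this would make $\oW$ a twist of the adjoint module, which has a zero weight. So $p=2$ and $\oW$ is a twist of the natural module, whence $a=h=1$ and $|W|=q^2$. In both cases (ii) holds, so the pairs are not bad after all.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AlG} J.L. Alperin \& D. Gorenstein. A vanishing theorem for cohomology. \emph{Proc. Amer. Math. Soc.} {\bf 32} (1972) 87--88.

\bibitem{AG} M. Aschbacher \& R. Guralnick. Some applications of the first cohomology group. \emph{J. Algebra} {\bf 90} (1984) 446--460.

\bibitem{AS} M. Aschbacher \& L. Scott. Maximal subgroups of finite groups. \emph{J. Algebra} {\bf 92} (1985) 44--80.

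\bibitem{BE} A. Ballester-Bolinches \& L.M. Ezquerro. \emph{Classes of finite groups}. Springer, Dordrecht, 2006.

\bibitem{CPS} E. Cline, B. Parshall \& L. Scott. Cohomology of finite groups of Lie type, I. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 45} (1975) 169--191.

\bibitem{DLR} E. Detomi, A. Lucchini \& C.M. Roney-Dougal. Coprime invariable generation and minimal-exponent groups. \emph{J. Pure Appl. Algebra} {\bf 219} (2015) 3453--3465.

\bibitem{DM} J.D. Dixon \& B. Mortimer. \emph{Permutation groups}. Springer, New York, 1996.

\bibitem{FG} J. Fulman \& R. Guralnick. Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements. \emph{Trans. Amer. Math. Soc.} {\bf 364} (2012) 3023--3070.

\bibitem{Ga} W. Gasch\"utz. Endliche Gruppen mit treuen absolut-irreduziblen Darstellungen. \emph{Math. Nachr.} {\bf 12} (1954) 253--255.

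\bibitem{GLS} D. Gorenstein, R. Lyons \& R. Solomon. \emph{The classification of the finite simple groups, Number 3}. Amer. Math. Soc., Providence, 1998.

\bibitem{GH} R. Guralnick \& C. Hoffman. The first cohomology group and generation of simple groups. In \emph{Groups and geometries (Siena, 1996)}, Birkh\"auser, Basel, 1998, 81--89.

\bibitem{GLT} R. Guralnick, M. Larsen \& P.H. Tiep. Representation growth in positive characteristic and conjugacy classes of maximal subgroups. \emph{Duke Math. J.} {\bf 161} (2012) 107--137.

\bibitem{Ho} R.B. Howlett. On the degrees of Steinberg characters of Chevalley groups. \emph{Math. Z.} {\bf 135} (1974) 125--135.

\bibitem{Hu} J.E. Humphreys. \emph{Modular representations of finite groups of Lie type}. Cambridge University Press, Cambridge, 2006.

\bibitem{Ja} G.D. James. On the minimal dimensions of irreducible representations of symmetric groups. \emph{Math. Proc. Cambridge Philos. Soc.} {\bf 94} (1983) 417--424.

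\bibitem{Ko} L.G. Kov\'acs. Maximal subgroups in composite finite groups. \emph{J. Algebra} {\bf 99} (1986) 114--131.

\bibitem{La} E. Landau. \"Uber die Klassenzahl der bin\"aren quadratischen Formen von negativer Discriminante. \emph{Math. Ann.} {\bf 56} (1903) 671--676.

\bibitem{LS} V. Landazuri \& G.M. Seitz. On the minimal degrees of projective representations of the finite Chevalley groups. \emph{J. Algebra} {\bf 32} (1974) 418--443.

\bibitem{LMS} M.W. Liebeck, B.M.S. Martin \& A. Shalev. On conjugacy classes of maximal subgroups of finite simple groups, and a related zeta function. \emph{Duke Math. J.} {\bf 128} (2005) 541--557.

\bibitem{LPS} M.W. Liebeck, C.E. Praeger \& J. Saxl. On the O'Nan--Scott theorem for finite primitive permutation groups. \emph{J. Austral. Math. Soc. Ser. A} {\bf 44} (1988) 389--396.

\bibitem{Lu} F. L\"ubeck. Small degree representations of finite Chevalley groups in defining characteristic. \emph{LMS J. Comput. Math.} {\bf 4} (2001) 135--169.

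\bibitem{Lu2} F. L\"ubeck. Computation of Kazhdan--Lusztig polynomials and some applications to finite groups. \emph{Trans. Amer. Math. Soc.} {\bf 373} (2020) 2331--2347.

\bibitem{PSS} B.J. Parshall, L.L. Scott \& D.I. Stewart. Shifted generic cohomology. \emph{Compos. Math.} {\bf 149} (2013) 1765--1788.

\bibitem{Pr} A.A. Premet. Weights of infinitesimally irreducible representations of Chevalley groups over a field of prime characteristic. \emph{Math. USSR-Sb.} {\bf 61} (1988) 167--183.

\end{thebibliography}
\end{document}
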